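\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\def\rmlabel{\upshape({\itshape \roman*\,})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\let\eps\varepsilon
\let\phi\varphi
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calr}{\mathcal{R}}
\DeclareMathOperator{\MOM}{MOM}
\DeclareMathOperator{\BDD}{BDD}

\begin{document}

\title[Counting from a single upper bound]{A counting lemma for sparse graphs and hypergraphs from a single upper bound}
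\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove counting and removal lemmas for every fixed graph, cliques included, in sparse graphs of density $p$ that are not assumed to lie in a pseudorandom host. The only extra hypothesis is that one complete bipartite graph $K_{k,\ell}$ has at most $C^{k\ell}$ times its expected number of homomorphic copies. Here $k$ is fixed, $C$ is an arbitrary constant, and $\ell$ is a large multiple of $\log(1/p)$. This order of $\ell$ is best possible. The same results hold for all linear hypergraphs of every uniformity. In particular, bounded codegrees alone suffice when $p\geq\exp(-c\sqrt{\log n})$.
\end{abstract}

\maketitle

\section{Introduction}

An $r$-uniform hypergraph, or \emph{$r$-graph}, is \emph{linear} if no two of its edges have more than one common vertex. Thus every graph is linear. For a finite set $V$ and a function $\phi\colon V^r\to\R$, put
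\[
 \|\phi\|_\square=\max_{u_1,\dots,u_r\colon V\to[0,1]}\big|\E\,\phi(x_1,\dots,x_r)u_1(x_1)\cdots u_r(x_r)\big|
\]
and
\[
 t(H,\phi)=\E\prod_{e\in E(H)}\phi(x_e),
\]
where the variables are independent and uniform in $V$ and every edge of $H$ carries a fixed order. The following counting lemma underlies the regularity method for graphs and linear hypergraphs (see~\cite{CGW,KNRS,Ro}).

\begin{theorem}\label{thm:dense}
For every linear $r$-graph $H$ and $\eps>0$ there is $\delta>0$ such that all $g,w\colon V^r\to[0,1]$ with $\|g-w\|_\square\leq\delta$ satisfy $|t(H,g)-t(H,w)|\leq\eps$.
\end{theorem}

For a hypergraph $G$ of density $p=o(1)$ one would like to take $g=\one_G/p$. This function is unbounded, and the conclusion is false without a further hypothesis. The usual remedy is to assume that $G$ lies in a very pseudorandom host~\cite{CFZ14,CFZ15,KRSS}; see~\cite{Co} for a survey.

Another line of work asks whether \emph{upper bounds} on $G$ itself can replace the host. Kohayakawa, R\"odl and Sissokho~\cite{KRS} counted triangle-free graphs when all codegrees are bounded and most are as expected. Kohayakawa, Mota, Schacht and Taraz~\cite{KMST1} extended this to linear hypergraphs without \emph{connectors}, which are an analogue of triangles. In~\cite{KMST2} they obtained a version of R\"odl's universality theorem~\cite{Ro} for these hypergraphs when $r=3$ and $G$ lies in a jumbled host, and they asked about larger $r$. Conlon, Fox, Sudakov and Zhao~\cite{CFSZ1,CFSZ2} counted $C_5$ and some other graphs of girth at least five in graphs with few $4$-cycles. None of these results covers the triangle.

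Bollob\'as and Riordan~\cite{BR} conjectured that, for $p=n^{-o(1)}$, upper bounds on the counts of all fixed graphs suffice for counting every graph. Sah, Sawhney, Tidor and Zhao~\cite{SSTZ} disproved this, already for triangles.

We determine how large the test graph has to be for an upper bound to suffice. A single bound, on a complete bipartite graph with $O(\log(1/p))$ edges, gives the counting and removal lemmas for any fixed graph, and the corresponding bound does the same for any fixed linear hypergraph. With $o(\log(1/p))$ edges, the triangle removal lemma fails.

Our tools come from the work of Kelley and Meka~\cite{KM} on Roth's theorem and from its adaptation to graphs~\cite{AFKLM,KLM}. The closest earlier result is the counting lemma of Filmus, Hatami, Hosseini and Kelman~\cite{FHHK}. It applies to all graphs, but it requires that no moderately large rectangle be denser than average by more than a factor close to~$1$, and so it concerns quasirandom graphs. Our hypothesis allows an arbitrary constant factor and an arbitrary dense model, as applications of the regularity method require. The new ingredient is a dense model theorem for grid norms (Lemma~\ref{lem:model}).

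Section~\ref{sec:main} states the results and outlines the argument. The lemmas are proved in Section~\ref{sec:lemmas}, the main theorems and their corollaries in Section~\ref{sec:proof}, and the optimality statements in Section~\ref{sec:opt}. We end with some open problems.

\section{Main results}\label{sec:main}

Let $G$ be an $r$-graph on a set $V$ of $n$ vertices and let $0<p\leq1$. Define $f_G\colon V^r\to\{0,1/p\}$ to be $1/p$ on the tuples that form an edge and $0$ elsewhere. Put
\[
 t_p(H,G)=t(H,f_G)=\frac{\hom(H,G)}{p^{|E(H)|}n^{|V(H)|}}.
\]
For $S\in V^{r-1}$, let $N_G(S)$ be the set of vertices that complete $S$ to an edge.

\begin{property}[$\MOM$ -- Moment property]
The $r$-graph $G$ satisfies $\MOM(k,\ell,C,p)$ if, for independent and uniform $S_1,\dots,S_k\in V^{r-1}$,
\[
 \E\left(\frac{|N_G(S_1)\cap\dots\cap N_G(S_k)|}{p^kn}\right)^{\ell}\leq C^{k\ell}.
\]
\end{property}

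For graphs this says that $t_p(K_{k,\ell},G)\leq C^{k\ell}$. The property is inherited by spanning subhypergraphs. Our main result is the following.

\begin{theorem}[Counting lemma]\label{thm:count}
Let $r,\Delta\geq2$, let $H$ be a linear $r$-graph of maximum degree at most $\Delta$, and put $k=2\Delta-2$. For all $C\geq1$ and $\eps>0$ there exist $\delta,K>0$ such that the following holds for every $0<p\leq 1$. Suppose that
\begin{enumerate}[label=\rmlabel]
\item\label{it:mom} $G$ is an $r$-graph on $V$ satisfying $\MOM(k,\ell_0,C,p)$ for some integer $\ell_0\geq K\log(2/p)$;
\item $w\colon V^r\to[0,C]$ satisfies $\|f_G-w\|_\square\leq\delta$.
\end{enumerate}
Then $|t_p(H,G)-t(H,w)|\leq\eps$.
\end{theorem}

For fixed $H$, the proof gives $K$ and $1/\delta$ polynomial in $C/\eps$. For the triangle we have $k=2$, so only the codegrees of pairs are involved.

\begin{theorem}[Removal lemma]\label{thm:removal}
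For $H$, $k$, $C$ and $\eps$ as in Theorem~\ref{thm:count}, there exist $\delta,K>0$ such that the following holds. If an $n$-vertex $r$-graph $G$ satisfies~\ref{it:mom} and $t_p(H,G)\leq\delta$, then one can delete at most $\eps pn^r$ edges of $G$ so that no homomorphic image of $H$ remains.
\end{theorem}

As in~\cite{KMST1,KMST2}, we write $\BDD(k,C,p)$ for the property that, for each $j\leq k$, any $j$ distinct $(r-1)$-sets have at most $Cp^jn$ common neighbours. We write $\calq(\eta,\delta,p)$ for the property that, whenever $U_1,\dots,U_r\subset V$ have at least $\eta n$ elements each, $(1\pm\delta)p|U_1|\cdots|U_r|$ tuples of $U_1\times\dots\times U_r$ form an edge.

\begin{corollary}\label{cor:bdd}
Let $H$, $k$, $C$ and $\eps$ be as in Theorem~\ref{thm:count} and let $0<\eta<1$. There exist $c,\delta>0$ such that the following holds for all sufficiently large $n$. If $p\geq\exp(-c\sqrt{\log n})$ and the $n$-vertex $r$-graph $G$ satisfies $\BDD(k,C,p)$, then the implications of Theorems~\ref{thm:count} and~\ref{thm:removal} hold for $G$ without assuming~\ref{it:mom}. If $G$ also satisfies $\calq(\eta,\delta,p)$, then $H$ has $(1\pm\eps)p^{|E(H)|}n^{|V(H)|}$ embeddings into $G$.
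\end{corollary}

Compared with~\cite{KMST2}, the last statement allows every uniformity and every linear $H$, and it needs no host. On the other hand, it does not reach polynomial densities. Theorem~\ref{thm:opt}\,\ref{it:poly} below shows that some such restriction is unavoidable.

We also obtain a version of Roth's theorem. For $A\subset\Z_N$, put $r_A(d)=|A\cap(A+d)|$.

\begin{corollary}\label{cor:roth}
For every $C\geq1$ there exist $c,K>0$ such that the following holds. Let $N$ be odd and let $A\subset\Z_N$ have $\alpha N>0$ elements. If
\[
 \E_{d\in\Z_N}\left(\frac{r_A(d)}{\alpha^2N}\right)^{\ell}\leq C^\ell
 \quad\text{for some integer }\ell\geq K\log(2/\alpha),
\]
then $x+z=2y$ has at least $c\alpha^3N^2$ solutions in $A$. In particular, there is $c'=c'(C)>0$ such that, if $N$ is large, $\alpha\geq\exp(-c'\sqrt{\log N})$ and $r_A(d)\leq C\alpha^2N$ for all $d\neq0$, then $A$ contains a non-trivial three-term progression.
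\end{corollary}

Up to the value of $c'$, this is the density of Behrend's progression-free sets~\cite{Be}. The next result shows that the order of $\ell_0$ in Theorems~\ref{thm:count} and~\ref{thm:removal} is correct.

\begin{theorem}\label{thm:opt}
\leavevmode
\begin{enumerate}[label=\rmlabel]
\item\label{it:log} For every $k\geq2$ there is $b\geq1$ such that, for every $\tau>0$, there is a sequence of graphs $G$, with densities $p\to0$, that have the following properties. Every edge lies in the same positive number of triangles, $\|f_G-1\|_\square\to0$, $t_p(K_3,G)\to e^{-\tau}$, and $\MOM(k,\ell,2,p)$ holds for all
\[
 \ell\leq\frac{\log(1/p)}{2\tau\max\{1,b\tau\}}.
\]
\item\label{it:poly} For every integer $d\geq4$ there is a sequence of $n$-vertex graphs $G$, with $p=n^{-1/(2d)}$, that satisfy $\BDD(2,d,p)$, $\|f_G-1\|_\square\to0$ and $t_p(K_3,G)\geq2-o(1)$.
\end{enumerate}
\end{theorem}

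Taking $\tau$ small in~\ref{it:log}, we see that $K$ in Theorem~\ref{thm:count} must tend to infinity as $\eps\to0$. Hence, for a sequence of graphs, the moment bound guarantees asymptotically correct triangle counts when $\ell_0/\log(2/p)\to\infty$, and it does not when this ratio is bounded. Taking $\tau$ large gives graphs with arbitrarily small $t_p(K_3,G)$ in which a third of the edges must be deleted to destroy all triangles. Hence the removal lemma fails for $\ell_0=o(\log(1/p))$.

We now describe the proof. A product of the weights $f_G$ over the edges of $H$ is at most $p^{-|E(H)|}$. Therefore an error in a codegree is harmless if it is small in $L^\ell$ for $\ell$ of order $\log(1/p)$ (Lemma~\ref{lem:control}). We show that, after a small loss in $L^1$, the function $f_G$ differs from a bounded function by an error of this kind (Lemma~\ref{lem:model}). The reason is that the ratios of consecutive moments of the codegree increase and, by $\MOM$, stay bounded. They are thus almost constant on a long interval, and this yields a cluster of $(r-1)$-tuples whose neighbourhoods all look like one function (Lemma~\ref{lem:cluster}). We remove such clusters one at a time, and we finish with Theorem~\ref{thm:dense}.

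\section{Main lemmas}\label{sec:lemmas}

\subsection{Grid norms}

Let $X$ and $Y$ be finite sets with their uniform measures. Inner products and $L^q$ norms are taken with respect to these measures unless we say otherwise. For $\phi\colon X\times Y\to\R$ write $\phi_x=\phi(x,\cdot)$. If $\phi\geq0$ or $k$ is even, define, as in~\cite{KLM},
\begin{equation}\label{eq:grid}
 \|\phi\|_{k,\ell}^{k\ell}
 =\E_{x_1,\dots,x_k}\Big(\E_y\prod_{i=1}^k\phi(x_i,y)\Big)^{\ell}
 =\E_{y_1,\dots,y_\ell}\Big(\E_x\prod_{j=1}^\ell\phi(x,y_j)\Big)^{k}.
\end{equation}
For $\phi\geq0$, the quantity $\|\phi\|_{k,\ell}$ is non-decreasing in $k$, in $\ell$ and in $\phi$. A function on $V^r$ is regarded as a function on $V^{r-1}\times V$, where the last coordinate is singled out unless another is specified. Then $\MOM(k,\ell,C,p)$ says that $\|f_G\|_{k,\ell}\leq C$.

For even $\ell$ and $\phi\colon V^r\to\R$ we have
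\begin{equation}\label{eq:cut}
 \|\phi\|_\square\leq\|\phi\|_{2,\ell}.
\end{equation}
Indeed, for $[0,1]$-valued $u$ and $u'$, the Cauchy--Schwarz inequality gives
\[
 \big|\E\,\phi(x,y)u(x)u'(y)\big|^2\leq\E_y\big(\E_x\,\phi(x,y)u(x)\big)^2
 \leq\E_{x,x'}|\langle\phi_x,\phi_{x'}\rangle|\leq\|\phi\|_{2,\ell}^2.
\]
The next fact is a form of the decoupling inequality of~\cite{KLM} (see also~\cite{AFKLM,FHHK}).

\begin{fact}\label{fact:dec}
Let $\phi_i\colon X_i\times Y\to\R$ for $1\leq i\leq d$, where $\phi_2,\dots,\phi_d\geq0$, and put $D(x_1,\dots,x_d)=\E_y\prod_i\phi_i(x_i,y)$.
\begin{enumerate}[label=\rmlabel]
\item\label{it:dec1} If $\phi_1\geq0$, then $\|D\|_\ell\leq\prod_{i}\|\phi_i\|_{d,\ell}$.
\item\label{it:dec2} If $\ell$ is even, then $\|D\|_\ell\leq\|\phi_1\|_{2,\ell}\prod_{i\geq2}\|\phi_i\|_{2d-2,\ell}$.
\end{enumerate}
\end{fact}

\begin{proof}
Put $\Phi_i(y_1,\dots,y_\ell)=\E_x\prod_j\phi_i(x,y_j)$. Then $\E D^\ell=\E\prod_i\Phi_i$, and $\|\Phi_i\|_k=\|\phi_i\|_{k,\ell}^\ell$ by~\eqref{eq:grid}. Apply H\"older's inequality, with exponents $d,\dots,d$ for~\ref{it:dec1} and $2,2d-2,\dots,2d-2$ for~\ref{it:dec2}.
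\end{proof}

\subsection{\texorpdfstring{$\MOM$}{MOM} implies a dense model}

The aim of this subsection is the following lemma. Note that $K_0$ depends neither on $\ell$ nor on the maximum of $f$.

\begin{lemma}\label{lem:model}
For all $C\geq1$ and $0<\eta\leq1$ there is an integer $K_0$ such that the following holds for every even $\ell\geq2$ and every $M\geq1$. If $f\colon X\times Y\to[0,\infty)$ satisfies $\|f\|_{2,K_0\ell}\leq C$, then there are functions $f',g\colon X\times Y\to\R$ with $0\leq f'\leq f$ and $0\leq g\leq M$ such that
\[
 \E(f-f')\leq\eta+\frac{24C^4}{M}
 \qquad\text{and}\qquad
 \|f'-g\|_{2,\ell}\leq\eta.
\]
\end{lemma}

We fix the constants
\[
 B=8C^4,\quad J=\Big\lceil\frac{9B}{\eta^2}\Big\rceil,\quad
 \beta=\frac1{3J},\quad\gamma=\frac{\beta^3}{27B},\quad
 K_0=2J\Big\lceil\frac B\gamma\Big\rceil.
\]
Let $\ell$ and $f$ be as in the lemma, and let $\mu$ be the uniform measure on $X$. We first find one cluster. The last step of the argument is the unbalancing argument of Kelley and Meka~\cite{KM}.

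\begin{lemma}\label{lem:cluster}
Let $\rho$ be a probability measure on $X$ with $\rho\leq\mu/\beta$. There are a probability measure $\alpha$, whose support is contained in that of $\rho$, and a measure $\alpha^*\leq\alpha$ of total mass at least $1-\beta$, such that the function $h=\int f_x\,d\alpha(x)$ on $Y$ satisfies
\[
 \|h\|_2^2\leq 3B
 \qquad\text{and}\qquad
 \iint\langle f_x-h,\,f_{x'}-h\rangle^\ell\,d\alpha^*(x)\,d\alpha^*(x')\leq\eta^{2\ell}.
\]
\end{lemma}

\begin{proof}
Put $L=J\ell$ and $N=K_0\ell/2=L\lceil B/\gamma\rceil$, and define
\[
 \kappa(x,x')=1+\langle f_x,f_{x'}\rangle,\qquad
 A_j=\iint\kappa^j\,d\rho\,d\rho,\qquad
 \lambda_j=A_{j+1}/A_j.
\]
We divide the proof into three steps.

\medskip
\noindent\textbf{Step 1: the ratios stabilize.}
Since $\kappa\geq1$, we have $A_j\geq1$ and $\lambda_0\geq1$. The Cauchy--Schwarz inequality gives $A_j^2\leq A_{j-1}A_{j+1}$, so the sequence $(\lambda_j)$ is non-decreasing. By hypothesis, $\|\kappa\|_{2N}\leq1+C^2$ with respect to $\mu\times\mu$. Therefore
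\[
 \lambda_N^N\leq\lambda_N\cdots\lambda_{2N-1}=\frac{A_{2N}}{A_N}\leq\beta^{-2}(1+C^2)^{2N}.
\]
As $N\geq\beta^{-3}\geq2\log_2(1/\beta)$, we obtain $\lambda_N\leq2(1+C^2)^2\leq B$. Splitting $[0,N]$ into $\lceil B/\gamma\rceil$ intervals of length $L$, we find $j$ with
\[
 \lambda_j\leq B\qquad\text{and}\qquad\lambda_{j+L}\leq\lambda_j+\gamma.
\]
Let $\pi$ be the probability measure on $X\times X$ with density $\kappa^j/A_j$ with respect to $\rho\times\rho$. Then
\begin{equation}\label{eq:pi}
 \int\kappa\,d\pi=\lambda_j
 \qquad\text{and}\qquad
 \int\kappa^L\,d\pi=\lambda_j\cdots\lambda_{j+L-1}\leq(\lambda_j+\gamma)^L.
\end{equation}

\medskip
\noindent\textbf{Step 2: choice of $\alpha$.}
Since $f\geq0$, the function $\kappa$ is a non-negative combination of products $u(x)u(x')$ with $u\geq0$. The same is then true of $\kappa^j$. Hence $\pi$ is the average of $\alpha\times\alpha$ over a random probability measure $\alpha$, whose support is contained in that of $\rho$. For each such $\alpha$ put
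\[
 \sigma=\iint\kappa\,d\alpha\,d\alpha
 \qquad\text{and}\qquad
 \sigma'=\Big(\iint\kappa^L\,d\alpha\,d\alpha\Big)^{1/L}\geq\sigma.
\]
By~\eqref{eq:pi} and Jensen's inequality, $\sigma$ has mean $\lambda_j\leq B$ and $\sigma'$ has mean at most $\lambda_j+\gamma$. Markov's inequality, applied to $\sigma$ and to $\sigma'-\sigma$, allows us to fix $\alpha$ with
\begin{equation}\label{eq:sigma}
 1\leq\sigma\leq3B\qquad\text{and}\qquad\sigma'\leq\sigma+3\gamma.
\end{equation}
We have $\sigma=1+\|h\|_2^2$, which gives the first assertion of the lemma.

\medskip
\noindent\textbf{Step 3: the neighbourhoods are close to $h$.}
Put
\[
 a(x)=\langle f_x-h,h\rangle\qquad\text{and}\qquad R(x,x')=\langle f_x-h,f_{x'}-h\rangle,
\]
so that
\begin{equation}\label{eq:split}
 \kappa(x,x')=\sigma+a(x)+a(x')+R(x,x').
\end{equation}
We have $\int a\,d\alpha=0$ and $\int\kappa(x,x')\,d\alpha(x')=\sigma+a(x)$. By Jensen's inequality,
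\[
 \sigma^2+\int a^2\,d\alpha\leq\iint\kappa^2\,d\alpha\,d\alpha\leq(\sigma+3\gamma)^2,
\]
and so $\int a^2\,d\alpha\leq27B\gamma=\beta^3$. Let $\alpha^*$ be the restriction of $\alpha$ to the set where $|a|\leq\beta$. Its mass is at least $1-\beta$ by Chebyshev's inequality. Since $L$ is even and $3\gamma\leq\beta$, it follows from~\eqref{eq:sigma}, \eqref{eq:split} and Minkowski's inequality that
\[
 \iint(\sigma+R)^L\,d\alpha^*d\alpha^*\leq(\sigma+3\beta)^L.
\]
Every moment of $R$ is non-negative, because
\begin{equation}\label{eq:pos}
 \iint R^i\,d\alpha^*d\alpha^*
 =\E_{y_1,\dots,y_i}\Big(\int\prod_{s=1}^i\big(f(x,y_s)-h(y_s)\big)\,d\alpha^*(x)\Big)^2.
\end{equation}
We expand $(\sigma+R)^L$ and keep only the term of degree $\ell$ in $R$. Since $\binom L\ell\geq J^\ell$, we get
\[
 \Big(\iint R^\ell\,d\alpha^*d\alpha^*\Big)^{1/\ell}
 \leq\frac\sigma J\Big(1+\frac{3\beta}\sigma\Big)^J
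 \leq\frac{3B}J\exp(3\beta J)\leq\frac{9B}J\leq\eta^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
Start with the measure $\mu$. While the current measure has mass greater than $\beta$, apply Lemma~\ref{lem:cluster} to its normalization, and subtract the largest multiple of $\alpha$ that leaves a non-negative measure. The support shrinks at every step, so the process ends. We obtain measures $\alpha_i$ and $\alpha_i^*$, functions $h_i$ and numbers $\theta_i>0$ with
\[
 \sum_i\theta_i\alpha_i\leq\mu\qquad\text{and}\qquad1-\beta\leq\sum_i\theta_i\leq1.
\]
Let $w_i$ be the density of $\theta_i\alpha_i^*$ with respect to $\mu$, and put $w_0=1-\sum_{i\geq1}w_i$. Then $0\leq w_0\leq1$ and $\E w_0\leq2\beta$. Let $\chi_i$ be the indicator function of $\{y\colon h_i(y)\leq M\}$, and define
\[
 f'(x,y)=\sum_{i\geq1}w_i(x)\chi_i(y)f(x,y),\qquad
 g(x,y)=\sum_{i\geq1}w_i(x)\chi_i(y)h_i(y).
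\]
Clearly $0\leq f'\leq f$ and $0\leq g\leq M$.

We first bound $\E(f-f')$. We have $\E_x(\E_yf)^2=\|f\|_{1,2}^2\leq C^2$ and $\int f_x\,d\alpha_i^*\leq h_i$. Hence
\begin{align*}
 \E(f-f')&\leq\E\,w_0(x)f(x,y)+\sum_{i\geq1}\theta_i\,\E_y(1-\chi_i)h_i\\
 &\leq C\sqrt{2\beta}+\sum_{i\geq1}\theta_i\frac{\|h_i\|_2^2}M\leq\eta+\frac{24C^4}M.
\end{align*}

Now put $\psi^i(x,y)=\chi_i(y)\big(f(x,y)-h_i(y)\big)$ for $i\geq1$, and $\psi^0=0$. For each $x$, the function $(f'-g)_x$ is the convex combination $\sum_{i\geq0}w_i(x)\psi^i_x$. As $\ell$ is even, Jensen's inequality gives
\[
 \|f'-g\|_{2,\ell}^{2\ell}
 \leq\E_{x,x'}\sum_{i,i'\geq1}w_i(x)w_{i'}(x')\langle\psi^i_x,\psi^{i'}_{x'}\rangle^\ell
 =\Big\|\sum_{i\geq1}\theta_i\Psi_i\Big\|_2^2,
\]
where $\Psi_i(y_1,\dots,y_\ell)=\int\prod_s\psi^i(x,y_s)\,d\alpha_i^*(x)$. The factor $\prod_s\chi_i(y_s)$ does not depend on $x$ and lies in $\{0,1\}$. Thus~\eqref{eq:pos} and Lemma~\ref{lem:cluster} give $\|\Psi_i\|_2\leq\eta^\ell$. The triangle inequality now yields $\|f'-g\|_{2,\ell}\leq\eta$.
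\end{proof}

\subsection{Grid norms control counts}

Fix a linear $r$-graph $H$ with $v$ vertices, $m\geq1$ edges and maximum degree at most $\Delta$, where $\Delta\geq2$. Put $k=2\Delta-2$ and note that $k\geq\Delta$. For a family $\boldsymbol\phi=(\phi_e)_{e\in E(H)}$ of functions on $V^r$, write $t(H,\boldsymbol\phi)=\E\prod_e\phi_e(x_e)$. We first record the estimate behind Theorem~\ref{thm:dense}.

\begin{fact}\label{fact:dense}
If $0\leq\phi_e\leq M_e$ for all $e\neq e_0$, then $|t(H,\boldsymbol\phi)|\leq\|\phi_{e_0}\|_\square\prod_{e\neq e_0}M_e$.
\end{fact}

\begin{proof}
Fix the variables outside $e_0$. By linearity, each $\phi_e$ with $e\neq e_0$ then depends on at most one variable.
\end{proof}

Given $p$, $\ell$ and $A\geq1$, call $\phi\colon V^r\to\R$ \emph{$A$-tame} if $0\leq\phi\leq A/p$ and $\|\phi\|_{k,\ell}\leq A$, whichever of the $r$ coordinates is singled out. Put $\Lambda(A)=(2A^\Delta)^v$.

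\begin{lemma}\label{lem:control}
Let $\ell$ be even, with $\ell\geq2v$ and $2^\ell\geq(A/p)^m$. Let $e_0\in E(H)$ and suppose that $\phi_e$ is $A$-tame for every $e\neq e_0$.
\begin{enumerate}[label=\rmlabel]
\item\label{it:L1} If $\phi_{e_0}$ is $A$-tame and $s=\E\phi_{e_0}$, then $t(H,\boldsymbol\phi)\leq\Lambda(A)\max\{s,\sqrt s\}$.
\item\label{it:grid} For arbitrary $\phi_{e_0}$ we have $|t(H,\boldsymbol\phi)|\leq2A^\Delta\Lambda(A)\|\phi_{e_0}\|_{2,\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be a vertex of $H$. Let $Z$ be the product of the $\phi_e$ over the edges that avoid $y$. Let $D$ be the product over the edges that contain $y$, averaged over $x_y$. Then $t(H,\boldsymbol\phi)=\E ZD$ and $\E Z=t(H-y,\boldsymbol\phi)$. If all factors of $Z$ are $A$-tame, then $0\leq Z\leq2^\ell$, and H\"older's inequality gives
\begin{equation}\label{eq:holder}
 |t(H,\boldsymbol\phi)|\leq\|D\|_\ell\,(\max Z)^{1/\ell}(\E Z)^{1-1/\ell}
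 \leq2\|D\|_\ell\;t(H-y,\boldsymbol\phi)^{1-1/\ell}.
\end{equation}
Since $H$ is linear, the sets $e\setminus\{y\}$ with $y\in e$ are pairwise disjoint. Hence Fact~\ref{fact:dec} applies to $D$.

For~\ref{it:L1}, delete the vertices outside $e_0$ one at a time. At each step $\|D\|_\ell\leq A^\Delta$ by Fact~\ref{fact:dec}\,\ref{it:dec1}. Thus~\eqref{eq:holder} gives $t(H,\boldsymbol\phi)\leq\Lambda(A)s^\theta$, where $\theta=(1-1/\ell)^{v-r}\in[1/2,1]$.

For~\ref{it:grid}, let $y$ be the last vertex of $e_0$. Fact~\ref{fact:dec}\,\ref{it:dec2} gives $\|D\|_\ell\leq A^{\Delta-1}\|\phi_{e_0}\|_{2,\ell}$. An $A$-tame function has mean at most $A$, so $t(H-y,\boldsymbol\phi)\leq A\Lambda(A)$, by~\ref{it:L1} if $H-y$ has an edge and trivially otherwise. Now apply~\eqref{eq:holder}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We may assume that $H$ has at least one edge and no isolated vertices, and that $\eps<1$. Let $e_1,\dots,e_m$ be the edges of $H$ and write $f=f_G$.

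In both proofs we fix constants $A\geq C$ and $\eta$, and then choose $K$ as follows. Let $K_0=K_0(C,\eta)$ be given by Lemma~\ref{lem:model}, and let $\ell$ be the least even integer with $\ell\geq2v$ and $2^\ell\geq(A/p)^m$. Then $\ell\leq K_1\log(2/p)$ for a constant $K_1=K_1(H,A)$, and we put $K=K_0K_1$. By monotonicity, hypothesis~\ref{it:mom} gives
\[
 \|f\|_{2,K_0\ell}\leq C\qquad\text{and}\qquad\|f\|_{k,\ell}\leq C.
\]
So Lemma~\ref{lem:model} applies to $f$. Since $f$ is symmetric, every function between $0$ and $f$ is $C$-tame. Every function with values in $[0,A]$ is $A$-tame.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Choose $M_1,\dots,M_m\geq48C^4$, in this order, so large that the numbers $s_i=48C^4/M_i$ satisfy
\begin{equation}\label{eq:M}
 \Lambda(C)\sqrt{s_i}\leq\frac\eps{3m}
 \qquad\text{and}\qquad
 s_i\,C^m\prod_{j<i}M_j\leq\frac\eps{6m}.
\end{equation}
Put $A=\max_iM_i$, and choose $\delta=\eta>0$ so small that
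\begin{equation}\label{eq:eta}
 \eta\leq\frac{24C^4}A,\qquad
 2A^\Delta\Lambda(A)\eta\leq\frac\eps{3m},\qquad
 2\eta\,C^m\prod_jM_j\leq\frac\eps{6m}.
\end{equation}
Apply Lemma~\ref{lem:model} with $M=M_i$ for each $i$. We obtain $0\leq f_i'\leq f$ and $0\leq g_i\leq M_i$ with
\[
 \E(f-f_i')\leq s_i\leq1\qquad\text{and}\qquad\|f_i'-g_i\|_{2,\ell}\leq\eta.
\]
Let $\mathbf f'$ and $\mathbf g$ be the families that assign $f_i'$ and $g_i$, respectively, to $e_i$. We pass from $f$ to $\mathbf f'$, then to $\mathbf g$, and then to $w$, changing one edge at a time.

When $f$ is replaced by $f_i'$ on $e_i$, the change is a count in which $e_i$ carries $f-f_i'$ and all functions are $C$-tame. By Lemma~\ref{lem:control}\,\ref{it:L1} and~\eqref{eq:M},
\[
 |t(H,f)-t(H,\mathbf f')|\leq\sum_i\Lambda(C)\sqrt{s_i}\leq\eps/3.
\]
When $f_i'$ is replaced by $g_i$, the other edges carry $A$-tame functions. By Lemma~\ref{lem:control}\,\ref{it:grid} and~\eqref{eq:eta},
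\[
 |t(H,\mathbf f')-t(H,\mathbf g)|\leq2mA^\Delta\Lambda(A)\eta\leq\eps/3.
\]
Finally, \eqref{eq:cut} gives
\[
 \|g_i-w\|_\square\leq\|g_i-f_i'\|_\square+\E(f-f_i')+\|f-w\|_\square\leq s_i+2\eta.
\]
We replace $g_i$ by $w$ in the order $i=m,m-1,\dots,1$. By Fact~\ref{fact:dense}, \eqref{eq:M} and~\eqref{eq:eta},
\[
 |t(H,\mathbf g)-t(H,w)|\leq\sum_i(s_i+2\eta)\,C^m\prod_{j<i}M_j\leq\eps/3.
\]
The three estimates together prove the theorem.
\end{proof}

For the removal lemma we use the weak regularity lemma for hypergraphs (see~\cite{KNRS}) in the following form. A \emph{cell} of a partition of $V$ is a product of $r$ parts, not necessarily distinct. A cell is \emph{$\xi$-regular} for $g$ if the function $g$ minus its mean on the cell has norm $\|\cdot\|_\square$ at most $\xi$, with averages taken over the cell.

\begin{fact}\label{fact:reg}
For all $r$, $M$ and $\xi>0$ there is $T$ such that, for every $g\colon V^r\to[0,M]$, there is a partition of $V$ into at most $T$ parts in which the cells that are not $\xi$-regular cover at most a $\xi$-fraction of $V^r$.
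\end{fact}

Indeed, if a partition fails, then refining it by the sets that witness irregularity increases the mean square of the cell averages by at least $\xi^3$. This can happen at most $M^2/\xi^3$ times.

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Put
\[
 \eps_0=\frac\eps5,\qquad A=M=\frac{24C^4}{\eps_0},\qquad
 \xi=\min\Big\{\frac{\eps_0}{(r+1)M},\frac{\eps_0^m}{2mM^{m-1}}\Big\}.
\]
Let $T$ be given by Fact~\ref{fact:reg} and put $\delta=(\xi/T)^v\eps_0^m/5$. Choose $\eta$ with $T^r\eta\leq\eps_0$ and $2mA^\Delta\Lambda(A)\eta\leq\delta$. Let $f'$ and $g$ be given by Lemma~\ref{lem:model}. Then $\E(f-f')\leq2\eps_0$, and Lemma~\ref{lem:control}\,\ref{it:grid} gives
\begin{equation}\label{eq:few}
 t(H,g)\leq t(H,f')+\delta\leq t(H,f)+\delta\leq2\delta.
\end{equation}

Apply Fact~\ref{fact:reg} to $g$. Call a cell \emph{bad} if it is not $\xi$-regular, or $g$ has mean less than $\eps_0$ on it, or one of its parts has fewer than $\xi n/T$ vertices. Let $\calr$ be the union of the bad cells. Then
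\[
 \E\,g\one_\calr\leq M\xi+\eps_0+rM\xi\leq2\eps_0.
\]
There are at most $T^r$ cells, so~\eqref{eq:cut} gives
\[
 \E\,f\one_\calr\leq\E(f-f')+T^r\|f'-g\|_\square+\E\,g\one_\calr\leq5\eps_0=\eps.
\]
Delete every edge of $G$ that has an ordering in $\calr$. At most $\eps pn^r$ edges are deleted.

Suppose that $H$ still has a homomorphism to what remains. It assigns a part to each vertex of $H$ in such a way that no edge of $H$ receives a bad cell. Restrict each variable in $t(H,g)$ to its part, and replace $g$ by its cell mean one edge at a time. By Fact~\ref{fact:dense},
\[
 t(H,g)\geq(\xi/T)^v\big(\eps_0^m-m\xi M^{m-1}\big)\geq(\xi/T)^v\eps_0^m/2>2\delta,
\]
which contradicts~\eqref{eq:few}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bdd}]
Take $K$ large enough for Theorems~\ref{thm:count} and~\ref{thm:removal} with $2C$ and $\eps/2$ in place of $C$ and $\eps$, and put $\ell_0=\lceil K\log(2/p)\rceil$. If $c$ is small and $n$ is large, then $p^{-k\ell_0}\leq\sqrt n$. The probability that two of $S_1,\dots,S_k$ have the same underlying set is at most $k^2r/n$. Hence the expectation in $\MOM$ is at most
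\[
 C^{\ell_0}+\frac{k^2r}{n}\,p^{-k\ell_0}\leq(2C)^{k\ell_0}.
\]
This proves the first assertion.

Now suppose that $\calq(\eta,\delta,p)$ holds. Every $U\subset V$ splits into at most $b=\lceil2/(1-\eta)\rceil$ sets $U'$ of size at most $(1-\eta)n$, and $\one_{U'}=\one_V-\one_{V\setminus U'}$. The maximum in the definition of $\|\cdot\|_\square$ is attained at indicator functions, so $\|f_G-1\|_\square\leq(2b)^r\delta$. For small $\delta$, Theorem~\ref{thm:count} with $w=1$ gives $t_p(H,G)=1\pm\eps/2$. The number of non-injective maps from $V(H)$ to $V$ is at most $v^2n^{v-1}=o(p^mn^v)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roth}]
We use the graph of Ruzsa and Szemer\'edi. Take three copies of $\Z_N$, with typical elements $x$, $y$ and $z$. Join $x$ to $y$ if $y-x\in A$, join $y$ to $z$ if $z-y\in A$, and join $x$ to $z$ if $z-x\in2\cdot A$. Call this graph $G$, and put $n=3N$ and $p=\alpha$.

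Consider the function $f_G$ restricted to an ordered pair of distinct parts. Its norm $\|\cdot\|_{2,\ell}$ is at most $\sqrt C$, by hypothesis. Now take a random pair of vertices from two prescribed parts, possibly equal. By Fact~\ref{fact:dec}\,\ref{it:dec1}, their number of common neighbours in any one part has $L^\ell$ norm at most $C\alpha^2N$. Hence $G$ satisfies $\MOM(2,\ell,C,p)$.

The $pn^2/9$ triangles $(x,x+a,x+2a)$ with $a\in A$ are edge-disjoint. Theorem~\ref{thm:removal} with $\eps=1/10$ therefore gives $t_p(K_3,G)>\delta$, for some $\delta=\delta(C)>0$. The number of triangles in $G$ is $N$ times the number of solutions of $x+z=2y$ in $A$, and the first assertion follows.

For the second, take $\ell=\lceil K\log(2/\alpha)\rceil$, with $K=K(C+1)$. If $c'$ is small and $N$ is large, the term $d=0$ contributes $\alpha^{-\ell}/N\leq1$ to the moment, so the first assertion applies with $C+1$ in place of $C$. There are only $\alpha N=o(\alpha^3N^2)$ trivial solutions.
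\end{proof}

\section{Optimality}\label{sec:opt}

For the first part of Theorem~\ref{thm:opt} we use the graphs of Sah, Sawhney, Tidor and Zhao~\cite{SSTZ}, with one more parameter. What we add is an estimate for the moments of unbounded order.

\begin{proof}[Proof of Theorem~\ref{thm:opt}\,\ref{it:log}]
Let $q\to\infty$ and put $d=\lfloor\tau q^2\rfloor$. Let $G$ be the graph on $[q]^d$ in which two vertices are adjacent if they differ in every coordinate. Its density is $p=(1-1/q)^d$, so $\log(1/p)=(1+o(1))\tau q$. Every edge lies in $(q-2)^d$ triangles, and
\[
 t_p(K_3,G)=\big(1-(q-1)^{-2}\big)^d\to e^{-\tau}.
\]
The eigenvalues of the integral operator with kernel $f_G$ are powers of $-1/(q-1)$, and the eigenvalue $1$ is simple. Hence $\|f_G-1\|_\square\leq1/(q-1)$.

Let $s$ be the number of distinct values among $k$ independent uniform elements of $[q]$, and put
\[
 \kappa=\frac{1-s/q}{(1-1/q)^k}.
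\]
Then $t_p(K_{k,\ell},G)=(\E\kappa^\ell)^d$ and $\E\kappa=1$. In what follows, implied constants depend only on $k$. We always have $\kappa=1+O(q^{-1})$, and $\kappa=1+O(q^{-2})$ if $s=k$. Since $s<k$ with probability $O(q^{-1})$, we get $\E(\kappa-1)^2=O(q^{-3})$. For $\ell\leq q$ we have $\max\{1,\kappa\}^\ell=O(1)$, so Taylor's theorem gives
\[
 \E\kappa^\ell\leq1+b\ell^2/q^3
\]
for some $b=b(k)\geq1$. If $q$ is large and $\ell$ is in the stated range, then $\ell\leq q/\max\{1,b\tau\}$. Hence
\[
 t_p(K_{k,\ell},G)\leq\exp(b\tau\ell^2/q)\leq e^\ell\leq2^{k\ell}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}\,\ref{it:poly}]
Let $q\to\infty$ through the primes. The vertices of $G$ are the polynomial maps $P\colon\F_q\to\F_q^2$ of degree less than $d$. Distinct vertices $P$ and $P'$ are adjacent if $P(s)=P'(s)$ for some $s$. Thus $n=q^{2d}$ and $p=1/q$. Distinct vertices agree at no more than $d-1$ points. The values of a uniform random vertex $Q$ at any four points are independent and uniform.

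Every degree is at most $pn$ and at least $(1-O(p))pn$. For distinct $P$ and $P'$, a common neighbour $Q$ must satisfy $Q(s)=P(s)$ and $Q(s')=P'(s')$ for some $s$ and $s'$. The pairs with $s\neq s'$ have total probability at most $q^{-2}$, and those with $s=s'$ at most $(d-1)q^{-2}$. So $\BDD(2,d,p)$ holds.

Let $\Pi_s$ be the operator with kernel $q^2\one[P(s)=P'(s)]$. It is the orthogonal projection onto the functions of $P(s)$. On functions of mean zero, the $\Pi_s$ have mutually orthogonal ranges. Hence the kernel $W$ of $q^{-1}\sum_s\Pi_s$ satisfies $\|W-1\|_\square\leq1/q$. Since $f_G\leq W$ and $\E(W-f_G)=O(1/q)$, we get $\|f_G-1\|_\square=O(1/q)$.

Finally, fix an edge $PP'$ and a point $s_0$ with $P(s_0)=P'(s_0)$. The event $Q(s_0)=P(s_0)$ has probability $q^{-2}$. Consider also the event that $Q(s)=P(s)$ and $Q(s')=P'(s')$ for some distinct $s$ and $s'$ at both of which $P$ and $P'$ disagree. By the Bonferroni inequalities, it has probability $q^{-2}-O(q^{-3})$. The two events occur together with probability at most $q^{-4}$. So every edge lies in at least $(2-o(1))p^2n$ triangles, and $t_p(K_3,G)\geq2-o(1)$.
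\end{proof}

\section{Concluding remarks}

We have not treated non-linear hypergraphs. For them, the sets $e\setminus\{y\}$ in the proof of Lemma~\ref{lem:control} overlap, and the dense model would have to capture structure on pairs of vertices. Does an upper bound on the count of one complete $r$-partite $r$-graph, of size polylogarithmic in $1/p$, imply the full hypergraph removal lemma? A positive answer should give a relative Szemer\'edi theorem that needs upper bounds only.

Although the order of $\ell_0$ is optimal, the range of densities in Corollary~\ref{cor:bdd} may not be. For a graph with degrees of order $pn$, the terms with $S_1=S_2$ show that hypothesis~\ref{it:mom} of Theorem~\ref{thm:count} forces $p\geq\exp(-O(\sqrt{\log n}))$. So this is the limit of the method. Theorem~\ref{thm:opt}\,\ref{it:poly} shows that the corollary fails for $p\geq n^{-c}$ if $c>0$ is not allowed to depend on $C$. We do not know whether bounded codegrees suffice for counting triangles throughout the range $p=n^{-o(1)}$.

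\end{document}
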